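\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,esint}
\usepackage[utf8]{inputenc}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\calD{\mathcal{D}}
\newcommand\calN{\mathcal{N}}
\newcommand\calJ{\mathcal{J}}
\newcommand\calQ{\mathcal{Q}}
\newcommand\M{\mathcal{M}}
\newcommand\dist{\mathrm{dist}}
\newcommand\Curl{\mathop{\mathrm{curl}}}
\newcommand\dive{\mathop{\mathrm{div}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE The optimal Bourgain--Brezis estimate for divergence-free measures in high dimension\\[5mm]}
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We prove that, in every sufficiently large dimension, round circles are the only extremals of the Bourgain--Brezis estimate for divergence-free measures, and we identify the optimal constant. In these dimensions this solves a problem raised by Brezis and Van Schaftingen in 2008.
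\end{minipage}
\end{center}

\section{Introduction}

In a crystal with dislocations the elastic strain $\beta$ is not a gradient. In three dimensions the rows of $\Curl\beta$ are divergence-free measures, typically carried by closed lines. Conti and Garroni \cite{CG} extended geometric rigidity \cite{FJM} and Korn's inequality to fields whose curl is a measure, with the scale-invariant exponent $1^*:=n/(n-1)$; the planar case goes back to \cite{GLP,MSZ}. All these results rest on the discovery by Bourgain and Brezis that a differential constraint compensates for the failure of the embedding of $W^{1,n}$ into $L^\infty$. Its basic form is
\begin{equation}\label{BB}
\Big|\int_{\R^n}\varphi\cdot d\mu\Big|\le C(n)\,|\mu|(\R^n)\,\|D\varphi\|_{L^n(\R^n)}
\qquad\text{if }\dive\mu=0 .
\end{equation}
This was proved for closed curves in \cite[Proposition~4]{BBM} and in general in \cite{BB04,BB07}; see also \cite{VS04}.

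Inequality \eqref{BB} contains an isoperimetric problem: among all systems of closed lines with given total length, which one generates the largest field? Brezis and Van Schaftingen \cite{BVS} asked for the optimal constant and whether it is attained, see also \cite[Section~1.3]{VS14}. Theorem \ref{main} answers both questions for large $n$, and determines all extremals.

We use the Euclidean (Frobenius) norm on matrices, and write $\M(\R^n;\R^n)$ for the bounded vector measures. A rectifiable curve $\gamma$ of length $L(\gamma)$ is identified with the measure $\gamma(\varphi):=\int\varphi(\gamma)\cdot\gamma'\,ds$. Let $\gamma_0(s):=(\cos s,\sin s,0,\dots,0)$. The stereographic map
\[
\Sigma:\R^n\to S^n\subset\R^2\times\R^{n-1},\qquad \Sigma(x):=\frac{(2x,|x|^2-1)}{1+|x|^2},
\]
fixes this circle. Points of $S^n$ have the form $\cos\alpha\,\gamma_0(s)+\sin\alpha\,\omega$, with $\alpha\in[0,\pi/2]$ and $\omega\in S^{n-2}\subset\{0\}\times\R^{n-1}$. We set $\rho(\alpha):=\cos\alpha\,\sin^{n-2}\alpha$ and
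\begin{equation}\label{kappa}
\kappa_n:=\min_{f(0)=1}\int_0^{\pi/2}\Big(f'^2+\frac{f^2}{\cos^2\alpha}\Big)^{n/2}\rho\,d\alpha,
\qquad A_n:=\big(2\pi\,|S^{n-2}|\,\kappa_n\big)^{-1/n}.
\end{equation}
With $f$ the minimizer, $\varphi_0:\R^n\to\R^n$ denotes the field $f(\alpha)\gamma_0'(s)$ composed with $\Sigma$.

\begin{theorem}\label{main}
There is $n_0$ such that, for all $n\ge n_0$, all $\mu\in\M(\R^n;\R^n)$ with $\dive\mu=0$ and all $\varphi\in C_c^\infty(\R^n;\R^n)$,
\begin{equation}\label{sharp}
\Big|\int_{\R^n}\varphi\cdot d\mu\Big|\le A_n\,|\mu|(\R^n)\,\|D\varphi\|_{L^n(\R^n)} .
\end{equation}
The constant is optimal, and $A_n\sim n^{3/2}/\sqrt{2\pi e}$ as $n\to\infty$.

Extend \eqref{sharp} by density to all $\varphi$ with $D\varphi\in L^n$. If $\mu\ne0$ and $D\varphi\ne0$, equality holds if and only if, up to a similarity of $\R^n$, $\mu$ is a multiple of $\gamma_0$ and $\varphi$ is a multiple of $\varphi_0$ plus a constant.
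\end{theorem}

This gives the optimal form of the Bourgain--Brezis decomposition. It also gives optimal inequalities in every dimension $d\ge2$, for other critical norms.

\begin{theorem}\label{cons}
Let $n\ge n_0$. The following estimates hold, and their constants are optimal.
\begin{enumerate}
\item[(i)] For every $\varphi:\R^n\to\R^n$ with $D\varphi\in L^n$ there is a function $u$ such that
\[
\|\varphi-Du\|_{L^\infty}\le A_n\|D\varphi\|_{L^n}.
\]
\item[(ii)] If $2\le d<n$, $\mu\in\M(\R^d;\R^d)$, $\dive\mu=0$ and $\Phi\in C_c^\infty(\R^d\times[0,\infty);\R^d)$, then
\[
\Big|\int\Phi(x,0)\cdot d\mu\Big|\le A_n\,|\mu|(\R^d)\Big(|S^{n-d-1}|\iint|D\Phi|^n\,y^{n-d-1}\,dx\,dy\Big)^{1/n}.
\]
\end{enumerate}
\end{theorem}

The energy in (ii) has the critical space $\dot W^{d/n,n}(\R^d)$ as its trace space. For $d=3$ the estimate applies to the rows of a dislocation density.

For $n=2$, Green's formula and the isoperimetric inequality show that the optimal constant in \eqref{BB} is $1/(2\sqrt\pi)$; the planar problem is studied in \cite{BVS}. To our knowledge the constant was not known for any $n\ge3$. We do not compute $n_0$, and whether circles are optimal in \eqref{BB} for $3\le n<n_0$ remains open. Related recent results are the sharp comparison of perimeter and fractional perimeter in the plane \cite{FI,LYYYZ}, which is a problem in codimension one, and the sharp conformally invariant curl--Sobolev inequality \cite{WZ}, which does not concern the $L^1$ endpoint.

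The difficulty is that competitors may be rough, knotted or tangled, that multiply covered circles are extremal as well, and that no symmetrization is available. We first find an extremal curve with a chord-arc bound. A potential estimate which is exact to relative order $1/n$, combined with a cone construction in hyperbolic space, shows that this curve is close to a circle. A second-order comparison, uniform in $n$, shows that it is a circle.

Several ideas are borrowed. Selecting a good competitor and then expanding near the round one follows \cite{Fu,CL}, and the use of Wirtinger's inequality goes back to Hurwitz \cite{Hu}. Cutting a curve along short chords is the surgery of Hernandez and Spector \cite{HS}; we combine it with uniform smoothness, so that nothing is lost in the constant. Counting non-flat scales by a square function is in the spirit of \cite{Jo}.

\section{Proof of the results for $n\ge n_0$}

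Throughout, $n$ is large, and
\[
\eps:=\frac1{n-1},\qquad p:=1^*=1+\eps,\qquad \nu:=\eps^{-1/p}\sim n .
\]
The constants $c,C>0$, and those implied by $O(\cdot)$, are \emph{independent of $n$}. The symbol $o(\cdot)$ refers to $n\to\infty$, uniformly in the curves considered.

From now on the volume measures of $\R^n$ and $S^n$ are divided by $|S^{n-2}|$. We denote them by $m$ and use them in all norms. With $c_n:=|S^{n-2}|/|S^{n-1}|\sim\sqrt{n/2\pi}$ we have $m(B_r)=r^n/(nc_n)$, so that $m(B_r)^{1/n}=(1+o(1))r$. The symbol $\E$ denotes the average over a unit vector $\omega$. For a divergence-free measure we define
\[
\|\mu\|:=\sup\{\mu(\varphi):\varphi\in C_c^\infty,\ \|D\varphi\|_n\le1\}.
\]
By a logarithmic cut-off and mollification, any bounded continuous $\varphi$ with $D\varphi\in L^n$ can be used as a test field. Let $R$ be the supremum of $\|\gamma\|/L(\gamma)$ over closed polygons, which is finite by \eqref{BB}. Our aim is to show that $R=R_0:=(2\pi\kappa_n)^{-1/n}$.

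We write $\varphi_B$ for the mean over a ball $B$, and $\varphi_h(y):=\varphi_{B_h(y)}$. Integration along segments gives $\fint_B|\varphi-\varphi_B|^n\le(4r)^n\fint_B|D\varphi|^n$, with $r$ the radius of $B$. Iterating along a chain of balls, for $B'\subset B$ of radius $r'$,
\begin{equation}\label{poinc}
\Big(\fint_{B'}|\varphi-\varphi_B|^n\Big)^{1/n}\le C\log(2r/r')\,\|D\varphi\|_{L^n(B)} .
\end{equation}
The derivative of $\Phi(y,h):=\varphi_h(y)$, paired with $(A,b)\in\R^{n\times n}\times\R^n$, equals $\fint_{B_1}D\varphi(y+h\xi):(A+b\otimes\xi)\,d\xi$. Since $\fint_{B_1}|A+b\otimes\xi|^2\le|A|^2+|b|^2$,
\begin{equation}\label{hyp}
|D\Phi(y,h)|\le\frac{1+o(1)}h\,\|D\varphi\|_n .
\end{equation}

The reduction to curves is usually derived from Smirnov's theorem \cite{Sm}. We use instead an argument from the theory of Ma\~n\'e's critical value \cite{CIPP}.

\begin{lemma}\label{gauge}
Let $\varphi\in C_c^\infty$ and let $\lambda$ be the supremum of $\gamma(\varphi)/L(\gamma)$ over closed polygons. There is a Lipschitz function $u$ with $|\varphi-Du|\le\lambda$, and $\mu(\varphi)\le\lambda|\mu|(\R^n)$ whenever $\dive\mu=0$.
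\end{lemma}
\begin{proof}
Let $u(x)$ be the supremum of $\gamma(\varphi)-\lambda L(\gamma)$ over polygonal paths from $0$ to $x$. Closing the path with a segment shows that $u$ is finite. Moreover $u(y)\ge u(x)+[x,y](\varphi)-\lambda|x-y|$ for all $x,y$, which gives the first assertion. If $\tilde u$ is a mollification of $u$, then $\mu(D\tilde u)=0$ by a cut-off argument, since $\tilde u$ grows at most linearly and $\mu$ is bounded. The second assertion follows.
\end{proof}

Next we describe the field generated by the circle.

\begin{lemma}\label{profile}
We have $\|\gamma_0\|\ge2\pi R_0$ and $R_0=(1+O(\eps))\nu$. There is a nonincreasing, absolutely continuous $a:[0,\pi/2]\to[0,1]$ with $a(0)=1$ such that, setting
\[
q:=(a^2+a'^2\cos^2\alpha)^{1/2},\qquad dE:=q^p\rho^{-\eps}d\alpha,\qquad E_0:=E(0,\pi/2),
\]
one has $(2\pi R_0)^p=2\pi E_0$ and $E_0=1/\eps+O(1)$. For some absolute $\alpha_0>0$ and all $0<\alpha\le\alpha_0$,
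\begin{equation}\label{aest}
a\ge\tfrac12,\quad |a'|\le C\alpha^{1/2},\quad dE=(1+O(\alpha))\alpha^{\eps-1}d\alpha,\quad E(\alpha,\tfrac\pi2)\le C+\log\tfrac1\alpha .
\end{equation}
\end{lemma}
\begin{proof}
On $(0,1)$ we have $\alpha^{\eps-1}\le\rho^{-\eps}\le(1+C\alpha^2)\alpha^{\eps-1}$, and so $\int_0^{\pi/2}\rho^{-\eps}\le1/\eps+C$. By H\"older's inequality, functions of finite energy in \eqref{kappa} are absolutely continuous on $[0,\pi/2]$, and they must vanish at $\pi/2$. A unique minimizer $f$ exists by convexity. It is nonnegative and nonincreasing, by comparison with $\alpha\mapsto\min_{[0,\alpha]}f_+$. From $1=\int|f'|$ we get $\kappa_n^{-\eps}\le\int\rho^{-\eps}\le 1/\eps+C$. Conformal invariance gives $\|D\varphi_0\|_n^n=2\pi\kappa_n$, and $\gamma_0(\varphi_0)=2\pi$. Hence $\|\gamma_0\|\ge2\pi R_0$.

Let $g:=\kappa_n^{-\eps}f$, $G:=(g'^2+g^2/\cos^2\alpha)^{1/2}$ and $a:=-\rho G^{n-2}g'\ge0$. The Euler--Lagrange equation reads
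\[
a'=-\rho G^{n-2}g/\cos^2\alpha,\qquad a(0)=1 .
\]
Thus $q=\rho G^{n-1}$ and $E_0=\int\rho G^n=\kappa_n^{-\eps}$, which is the stated identity.

Since $a\le1$, we have $|g'|\le\rho^{-\eps}$ and $g\le C\log(2/\alpha)$ on $(0,1)$. As long as $a\ge\frac12$ we have $G\ge\frac12\alpha^{\eps-1}$, and hence $|a'|\cos\alpha/q=g/(G\cos\alpha)\le C\alpha^{1/2}$. For small $\alpha$ this gives $q\le2a$ and $|a'|\le C\alpha^{1/2}$, so by continuity $a\ge\frac12$ up to an absolute $\alpha_0$. The formula for $dE$ follows. In particular $E(0,\alpha)=\alpha^\eps/\eps+O(\alpha)\ge1/\eps-\log(1/\alpha)-C$. Together with $E_0\le1/\eps+C$ this proves the remaining assertions.
\end{proof}

An arc or a closed curve is called \emph{$\Lambda$-chord-arc} if the distance along the curve between any two of its points is at most $\Lambda$ times their Euclidean distance. The next lemma says that at small scales such a curve generates no more field than a straight line. The precision $o(\eps)$ in (ii) is essential, since $\|\gamma\|$ is of order $n$ and the shape of the curve only enters at order one.

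\begin{lemma}\label{small}
Let $\gamma$ be a $\Lambda$-chord-arc arc or closed curve of length $\ell$, let $\Omega$ be its $h$-neighborhood, and let $\varphi$ be Lipschitz. Then
\[
|\gamma(\varphi-\varphi_h)|\le K\,\nu\,\ell^{1/p}h^{1/n}\,\|D\varphi\|_{L^n(\Omega)},
\]
where {\rm(i)} $K=(Cn\Lambda)^\eps$ in general, and {\rm(ii)} $K=1+o(\eps)$ if $\Lambda\le n^4$ and $h\le\ell$.
\end{lemma}
\begin{proof}
\emph{Step 1: proof of (i).} We parametrize $\gamma$ by arc length on $[0,\ell]$. For $x=\gamma(s)+r\omega$, with $\omega=\omega(s,x)\in S^{n-1}$, let
\[
k(s,x):=c_n(1-r^n/h^n)_+\,r^{1-n},\qquad P(s,x):=\gamma'(s)\otimes\omega,
\]
and set $N:=\int kP\,ds$, $U:=\int k\,ds$. In polar coordinates one finds $\gamma(\varphi_h-\varphi)=\int N:D\varphi\,dm$, so we have to bound $\int|N|^pdm$.

Let $r_j:=2^{-j}h$ and $w_j:=\int_{r_{j+1}}^{r_j}r^{\eps-1}dr$ for $j\ge0$. Then $w_j\le h^\eps$ and $\sum w_j=h^\eps/\eps$. Let $\E_{s,j}$ be the average over $x=\gamma(s)+r\omega$, with $\omega$ uniform and $r\in(r_{j+1},r_j)$ weighted by $r^{\eps-1}$. With $W:=r^{n-2}U(x)$, for any $\theta(s,x)\ge0$ we have
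\begin{equation}\label{shell}
\iint\theta\,k\,U^\eps\,ds\,dm\le\sum_jw_j\int_0^\ell\E_{s,j}(\theta W^\eps)\,ds .
\end{equation}
The integral of $k(s',\cdot)$ over $B_{r_j}(\gamma(s))$ is at most $Cr_j\min\{1,r_j^2/|\gamma(s')-\gamma(s)|^2\}$. Integrating in $s'$ with the chord-arc bound,
\begin{equation}\label{EW}
\E_{s,j}W\le Cc_nr_j^{-2}\int_{B_{r_j}(\gamma(s))}U\,dm\le Cn\Lambda .
\end{equation}
Jensen's inequality and \eqref{shell} give $\int U^pdm\le(Cn\Lambda)^\eps\ell h^\eps/\eps$. Since $|N|\le U$, this proves (i).

\emph{Step 2: oscillations of the tangent.} We now make the assumptions of (ii), and set $\eta:=n^{-1/4}$. Let
\[
Z(s,r):=\frac nr\int_{\{s'\in[0,\ell]:\,|s'-s|<r/n\}}|\gamma'(s')-\gamma'(s)|^2ds'\quad\text{if }r\le h/4,
\]
and $Z:=0$ otherwise. Fix $x$ and a unit matrix $\Pi$ with $N=|N|\Pi$. Then $U-|N|=\frac12\int k|P-\Pi|^2ds$ and $|\gamma'-\Pi\omega|\le|P-\Pi|$. If $r=|x-\gamma(s)|\le h/4$ and $|s'-s|<r/n$, the values of $k$ at $s$ and $s'$ are comparable, the same holds for $r$, and the values of $\omega$ differ by at most $2/n$. By Fubini's theorem, $\int kZ\,ds\le C(U-|N|)+Cn^{-2}U$. Hence, for a small $c>0$,
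\[
|N|\le\int k\theta\,ds+Cn^{-2}U,\qquad\theta:=(1-\eta)\frac{|N|}U+\eta(1-cZ)\in[0,1].
\]
We use $|N|^p\le|N|U^\eps$. The term $Cn^{-2}U^p$ is negligible by Step 1, so it suffices to bound the right-hand side of \eqref{shell} by $(1/\eps+o(1))\ell h^\eps$.

Extend $\gamma'$ by zero and let $t_\tau(s):=\frac1\tau\int_s^{s+\tau}\gamma'$. The parallelogram law gives $\|t_{2\tau}-t_\tau\|_2^2=\|t_\tau\|_2^2-\|t_{2\tau}\|_2^2$. The sum of these quantities over $\tau=\pm2^i$, $i\in\mathbb Z$, is therefore at most $2\ell$. We call $(s,j)$ exceptional if $j\le1$, or $\dist(s,\{0,\ell\})\le n^6r_j$, or
\[
\sum_{\tau=\pm2^i,\ r_j/(8n)\le|\tau|\le n^6r_j}|t_{2\tau}(s)-t_\tau(s)|>\eta .
\]
This sum has $O(\log n)$ terms, and each $\tau$ occurs for $O(\log n)$ values of $j$. The measures of the sets of exceptional $s$ thus add up, over $j$, to at most $C\eta^{-2}\ell\log^2n$. By \eqref{EW} we always have $\E_{s,j}W^\eps\le1+C\eps\log n$. The excess over $1$ of the exceptional pairs hence contributes at most $C\eps\eta^{-2}\ell h^\eps\log^3n=o(1)\ell h^\eps$ to \eqref{shell}.

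It remains to prove that
\begin{equation}\label{goal}
\E_{s,j}(\theta W^\eps)\le1+o(\eps)\qquad\text{if $(s,j)$ is not exceptional.}
\end{equation}
If $Z(s,r_{j+1})\ge\eta$, then $\theta\le1-c\eta^2$ on the whole shell, and \eqref{goal} follows from \eqref{EW}.

\emph{Step 3: flat scales.} Let $Z(s,r_{j+1})<\eta$ and $e:=\gamma'(s)$. Then $|t_\tau(s)-e|\le C\eta^{1/2}$ for the two shortest $\tau$ in the sum above, and so for all of them. Since $\frac1\tau\int_s^{s+\tau}|\gamma'-e|^2=2(1-e\cdot t_\tau(s))$, for $r\in(r_{j+1},r_j)$ the rescaled curve
\[
v(u):=\frac{\sqrt n}r\Big(\gamma\big(s+\tfrac{ur}{\sqrt n}\big)-\gamma(s)\Big),\qquad|u|\le n^{11/2},
\]
satisfies $|\int_0^u|v'-e||\le C\eta^{1/4}(1+|u|)$. The rest of the curve is at distance at least $nr$ from $\gamma(s)$. Its contribution to $W$ is at most $2c_nr^{n-2}\int_{n^5r}^\infty(\tau/2n^4)^{1-n}d\tau=o(1)$.

Let $x=\gamma(s)+r\omega$, and define
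\[
G:=\sqrt n\,\omega,\qquad g:=G\cdot e,\qquad S:=\int\frac{|G\cdot(v'-e)|}{1+u^2}\,du .
\]
Then $\E g^2=1$ and $\E S\le C\eta^{1/4}$. We call $x$ good if $|g|\le\log n$ and $S\le\eta^{1/8}$. The bad points have probability $b\le2/\log^2n$. By Jensen's inequality and \eqref{EW},
\begin{equation}\label{bad}
\E_{s,j}\big(1_{\rm bad}(\theta W^\eps-1)\big)\le b\big((Cn^5/b)^\eps-1\big)=o(\eps).
\end{equation}

Let $x$ be good. Its distance from the point of parameter $u$ is $r\,r_u$, where $r_u^2=1+Q(u)/n$ and $Q:=|v|^2-2G\cdot v$. Since $|G\cdot(v-ue)|\le S(1+u^2)$,
\[
Q(u)=(u-g)^2-g^2+o(1)\big(1+(u-g)^2\big).
\]
In the variable $u$, the measure $e^{-g^2/2}r^{n-2}k(s',x)\,ds'$ has density
\[
e^{-g^2/2}\,\frac{c_n}{\sqrt n}\,\big(1-(rr_u/h)^n\big)_+\,(1+Q/n)^{(1-n)/2}.
\]
As a function of $u-g$ this converges locally uniformly to the standard Gaussian, and it is bounded by $C/(1+(u-g)^2)$. Both facts are uniform over good points. In particular $W=(1+o(1))e^{g^2/2}$.

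Let $\omega_u$ be the direction from the point of parameter $u$ to $x$. The law of cosines reads
\[
|v(u)-v(\bar u)|^2/n=(r_u-r_{\bar u})^2+2r_ur_{\bar u}(1-\omega_u\cdot\omega_{\bar u}).
\]
For bounded $u-g$ and $\bar u-g$ it gives $n(1-\omega_u\cdot\omega_{\bar u})=\frac12(u-\bar u)^2+o(1)$. Now $1-|N|^2/U^2$ is at least the double average of $1-|\omega(s',x)\cdot\omega(s'',x)|\ge0$ with respect to the probability measure $k\,ds/U$. The Gaussian double average of $\frac12(u-\bar u)^2$ is $1$, and so $|N|/U\le1-\eps/2+o(\eps)$. At good points we conclude that
\[
\theta W^\eps\le1+\tfrac\eps2(g^2-1)+o(\eps).
\]
Since $\E_{s,j}(1_{\rm good}(g^2-1))\le b=o(1)$, this and \eqref{bad} prove \eqref{goal}.
\end{proof}

We can now produce an extremal curve to which (ii) applies. The auxiliary seminorm is only needed for the equality cases.

\begin{lemma}\label{select}
Let $[\cdot]\le\|\cdot\|$ be a seminorm on divergence-free measures. Assume that $[\gamma]/L(\gamma)$ is invariant under translations and dilations, and has supremum $R$ over closed polygons. Then there is an $n^4$-chord-arc closed curve with $[\gamma]=\|\gamma\|=R\,L(\gamma)>0$.
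\end{lemma}
\begin{proof}
Let $\calN:=\|\cdot\|+[\cdot]$. For closed curves of length at most one, \eqref{hyp} gives $|(\gamma-\tilde\gamma)(\varphi_h)|\le Ch^{-1}\|\gamma-\tilde\gamma\|_{L^\infty}\|D\varphi\|_n$. By Lemma \ref{small}(i), uniform convergence therefore implies convergence in $\|\cdot\|$, provided the number of edges or the chord-arc constant stays bounded. In particular $\calN(\gamma)/L(\gamma)$ has a maximum $M_N$ over closed polygons with at most $N$ edges, and $M_N\to2R$. Take $N$ so large that $M_N\ge(2-n^{-2})R$, and a maximizer $\gamma$ with the fewest edges. We show that $\gamma$ is $n^4$-chord-arc. Recall that $R\ge R_0\ge(1-C\eps)\nu$, by Lemmas \ref{gauge} and \ref{profile}.

\emph{Adjacent edges.} Suppose that two adjacent edges form an angle $\vartheta$ with $\sin(\vartheta/2)\le2n^{-4}$, and let $e$ be the length of the shorter one. We cut off the isosceles triangle $T$ with legs $e$ and base $d\le4en^{-4}$. The remaining polygon has at most $N$ edges, so
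\[
\|T\|\ge\tfrac12\calN(T)\ge\tfrac12M_N(2e-d)\ge(1-C\eps)\,2e\nu .
\]
Now take $h=e/n$. We apply Lemma \ref{small}(ii) to the legs and (i) to the base, and bound $|T(\varphi_h)|$ by $Ced\,h^{-1}\|D\varphi\|_n$ using Stokes' theorem. This gives $\|T\|\le(n^{-1/n}+C\eps)\,2e\nu$, a contradiction for large $n$. Points on adjacent edges therefore satisfy the chord-arc bound with constant $n^4/2$.

\emph{Non-adjacent edges.} These do not meet, since otherwise $\gamma$ would split into two polygons with fewer edges, one of them a maximizer. The best chord-arc constant $\Lambda$ of $\gamma$ is thus finite. Suppose that $\Lambda>n^4$. Choose two points, at distance $d$ in space and $\ell$ along $\gamma$, with $\lambda:=\ell/d>\Lambda/2$. They lie on non-adjacent edges. Their chord splits $\gamma=\gamma_1+\gamma_2$ into closed polygons with at most $N$ edges, where $\gamma_1$ contains the shorter arc. Maximality gives
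\[
\|\gamma_1\|+\|\gamma_2\|-\|\gamma\|\le2dM_N\le4Rd,\qquad\|\gamma_i\|\ge\tfrac12M_N(L(\gamma_i)-2d)\ge\tfrac12R\ell .
\]
Hence there is $\varphi\in C_c^\infty$ with $\|D\varphi\|_n=1$ such that $T_i:=\gamma_i/\|\gamma_i\|$ satisfies $T_i(\varphi)\ge1-10/\lambda$ for $i=1,2$.

We construct a field which separates $T_1$ from $T_2$. Let $\Gamma$ be the shorter arc without its two end pieces of length $d$, and let $B$ be the ball of radius $3\ell$ centered at one of the two points. Set
\[
r:=\frac d{2\lambda},\qquad\psi:=\big(1-\dist(\cdot,\Gamma)/r\big)_+\,(\varphi-\varphi_B).
\]
Since $r\le d/\Lambda$, the field $\psi$ vanishes on the longer arc. Its support is covered by $C\lambda^2$ balls of radius $2r$, so \eqref{poinc} gives $\|D\psi\|_n\le C\lambda^{2/n}\log\lambda\le C\lambda^{1/10}$. By Lemma \ref{small}(i) with $h=d$, and \eqref{poinc}, the integrals of $\psi$ and of $\varphi-\varphi_B$ along the chord and along the two end pieces are bounded by $CRd\lambda^{1/5}$. Therefore
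\[
T_1(\psi)-T_2(\psi)\ge T_1(\varphi)-C\lambda^{-4/5}\ge\tfrac12 .
\]
By H\"older's inequality, the second derivative of $\tau\mapsto\|D\varphi+\tau D\psi\|_n^2$ is at most $2(n-1)\|D\psi\|_n^2$. Thus, for $\tau>0$,
\[
2-\frac{20}\lambda+\frac\tau2\le T_1(\varphi+\tau\psi)+T_2(\varphi-\tau\psi)\le2+Cn\tau^2\lambda^{1/5}.
\]
Choosing $\tau=\lambda^{-1/2}$ we obtain $\lambda\le Cn^{10/3}$, which contradicts $\lambda>n^4/2$.

Finally we scale the maximizers to length one, translate them, and parametrize them by arc length. As $N\to\infty$ a subsequence converges uniformly, and hence in $\|\cdot\|$, to an $n^4$-chord-arc curve with $L(\gamma)\le1$ and $\calN(\gamma)=2R$. Since $[\gamma]\le\|\gamma\|\le RL(\gamma)$ by Lemma \ref{gauge}, the proof is complete.
\end{proof}

We call a closed curve \emph{normalized} if it is parametrized by arc length on $\R/2\pi\mathbb Z$ and has mean zero. Denoting averages by $\langle\cdot\rangle$, its Wirtinger deficit is
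\[
\calD(\gamma):=\langle1-|\gamma|^2\rangle=\langle|\gamma'|^2-|\gamma|^2\rangle\ge0 .
\]
By Parseval's identity, $\gamma$ is within $C\calD^{1/2}$ in $H^1$ of its first harmonic $u\cos s+v\sin s$. Since $|\gamma'|=1$, the pair $(u,v)$ is within $C\calD^{1/2}$ of an orthonormal pair. After a rotation we thus have
\begin{equation}\label{wirt}
\|\gamma-\gamma_0\|_{H^1}^2\le C\,\calD(\gamma).
\end{equation}
The curve $z:=\Sigma\circ\gamma$ has speed $\sigma:=2/(1+|\gamma|^2)$. The optimality of the circle comes from the two relations
\begin{equation}\label{two}
\sigma|\gamma|\le1,\qquad\langle\sigma^{-1}\rangle=1-\calD(\gamma)/2 .
\end{equation}

\begin{lemma}\label{global}
Every normalized $n^4$-chord-arc curve satisfies $\|\gamma\|\le2\pi R_0-\pi\calD(\gamma)+o(1)$.
\end{lemma}
\begin{proof}
Fix $t\in(0,\alpha_0)$; within the proof $o(1)$ may depend on $t$. Let $\|D\varphi\|_n=1$. By \eqref{hyp}, the derivative of $\Phi(y,h)=\varphi_h(y)$ has norm at most $1+o(1)$ in the hyperbolic metric of the half-space. The map $\Xi(x,h):=(x_1,\dots,x_n,h)/(1-x_{n+1})$ is an isometry onto this half-space from the hemisphere $\{(x,h)\in S^{n+1}:h>0\}$, with the round metric divided by $h^2$. Let
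\[
\phi(s,\alpha):=\Phi\big(\Xi(\cos\alpha\,z(s),\sin\alpha)\big).
\]
Since $|\gamma|\le\pi$, we have $\Xi(\cos t\,z,\sin t)=(\gamma,t/\sigma)+O(t^2)$. This point has hyperbolic distance $\log(2/\sigma)+O(t)$ from $(\gamma,t/2)$. Therefore
\begin{equation}\label{g1}
\gamma(\varphi_{t/2})\le\int\phi(s,t)\cdot\gamma'ds+2\pi\langle\log(2/\sigma)\rangle+Ct+o(1).
\end{equation}
As $\phi(\cdot,\pi/2)$ is constant, integration by parts gives
\[
a(t)\int\phi(s,t)\cdot\gamma'ds=-\int_t^{\pi/2}\!\!\int(a\,\gamma'\cdot\phi_\alpha-a'\gamma\cdot\phi_s)\,ds\,d\alpha .
\]
The derivatives of $(\cos\alpha\,z,\sin\alpha)$ in $\alpha$ and $s$ are orthogonal, with round lengths $1$ and $\sigma\cos\alpha$. By \eqref{two} the integrand is bounded by $(1+o(1))q/\sin\alpha$. H\"older's inequality gives
\[
\int_t^{\pi/2}\frac q{\sin\alpha}\,d\alpha\le E(t,\tfrac\pi2)^{1/p}(\sin t)^{-1/n}=E(t,\tfrac\pi2)+o(1).
\]
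Using \eqref{aest} to divide by $a(t)$, we obtain
\begin{equation}\label{g2}
\int\phi(s,t)\cdot\gamma'ds\le2\pi E(t,\tfrac\pi2)+Ct+o(1).
\end{equation}
By \eqref{aest} we also have $(t/2)^\eps/\eps=E_0-E(t,\frac\pi2)-\log2+O(t)+o(1)$. The derivative of $x^{1/p}$ is $1+o(1)$ for $x$ of order $n$, so Lemma \ref{small}(ii) yields
\begin{equation}\label{g3}
\gamma(\varphi-\varphi_{t/2})\le2\pi R_0-2\pi E(t,\tfrac\pi2)-2\pi\log2+Ct+o(1).
\end{equation}
We add \eqref{g1}--\eqref{g3} and use $\langle\log\sigma^{-1}\rangle\le-\calD/2$, which follows from \eqref{two}. Since $t$ was arbitrary, this proves the assertion.
\end{proof}

To remove the error $o(1)$ we transplant the exact field of the circle. We begin with Lipschitz perturbations.

\begin{lemma}\label{local}
There are absolute constants $\delta,c>0$ such that, for large $n$, every normalized curve $\hat\gamma$ with $\|\hat\gamma'-\gamma_0'\|_{L^\infty}\le\delta$ satisfies $\|\hat\gamma\|^p\le2\pi E_0-c\,\calD(\hat\gamma)$.
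\end{lemma}
\begin{proof}
We shall choose, in this order, $t\in(0,\alpha_0/2)$, an integer $k\ge 1$, $\delta\le t/2$, and a lower bound for $n$. Subscripts indicate the dependence of constants on these parameters, and $o(1)$ may depend on them. Write $\calD:=\calD(\hat\gamma)$ and $X:=\hat\gamma-\gamma_0$. On parametrized circles the $H^1$ and $W^{1,\infty}$ distances are comparable. After a rotation we can therefore assume both \eqref{wirt} and $\|X\|_{W^{1,\infty}}\le C\delta$.

\emph{Step 1: construction.} Let $H$ be the part of the Fourier series of $\hat\gamma$ with frequencies of modulus larger than $k$, and $\calD_k:=\langle|H'|^2\rangle\le C\calD$. Let $z:=\Sigma\circ\hat\gamma$, let $V$ be its component in $\R^{n-1}$, and let $Y$ be the part of $V$ with frequencies of modulus at most $k+1$. Up to an error of size $C\delta\calD^{1/2}$ in $H^1$, $V$ equals $(X_3,\dots,X_n,\gamma_0\cdot X)$. Hence, with $b(s):=|X|+|X'|+|Y'|+|Y''|$,
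\begin{equation}\label{freq}
\langle|V'-Y'|^2\rangle\le C\calD_k+C\delta^2\calD,\qquad b\le C_k\delta,\qquad\langle b^2\rangle\le C_k\calD .
\end{equation}
In the coordinates $(s,\alpha,\omega)$ of $S^n$ we define
\[
F:=\cos\alpha\,z(s)+\sin\alpha\,\omega-\cos\alpha\sin\alpha\,(\omega\cdot Y'(s))\,\gamma_0'(s),
\]
and extend $F$ one-homogeneously to $\R^{n+1}$. The map $F-\mathrm{id}$ has Lipschitz constant at most $C\|b\|_{L^\infty}$. Thus $\Psi:=F/|F|$ is a bi-Lipschitz homeomorphism of $S^n$, with constant at most $2$ for small $\delta$, and its Jacobian is $J=\det DF/|F|^{n+1}$.

Let $\zeta(\alpha)$ be $0$ on $[0,t]$, $1$ on $[2t,\pi/2]$, and affine in between. Set
\[
w:=a(\alpha)\big(\hat\gamma(s)-\zeta(\alpha)H(s)\big),\qquad K:=w_s\otimes\Psi_\alpha-w_\alpha\otimes\Psi_s .
\]
Let $\tilde\varphi:=\varphi\circ\Sigma^{-1}$. Since $\Psi=z$ at $\alpha=0$ and $\Psi=\omega$ at $\alpha=\pi/2$, integration by parts gives
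\begin{equation}\label{stokes}
\hat\gamma(\varphi)=-\E\iint K:D\tilde\varphi(\Psi)\,ds\,d\alpha .
\end{equation}
Integration against $m$ on $S^n$ is $\E\iint\cdot\,\rho\,ds\,d\alpha$. H\"older's inequality, a change of variables and conformal invariance give
\[
\|\hat\gamma\|^p\le\mathcal E(K):=\E\iint|K|^pJ^{-\eps}\rho^{-\eps}\,ds\,d\alpha .
\]
We shall prove that
\begin{equation}\label{EK}
\mathcal E(K)\le2\pi E_0-c\,\calD .
\end{equation}

\emph{Step 2: averaging in $\omega$.} Let $(g_{ij})$ be the Gram matrix of the projections of $F_\alpha$ and $F_s/\cos\alpha$ onto $F^\perp$. Since $(n+1)\eps-p=\eps$, we have $|K|^pJ^{-\eps}=\calQ^{p/2}\calJ^\eps$, where
\[
\calQ:=g_{11}|w_s|^2-2g_{12}\cos\alpha\,w_s\cdot w_\alpha+g_{22}\cos^2\alpha\,|w_\alpha|^2,\qquad\calJ:=\frac{|F|}{\det DF}.
\]
The $g_{ij}$ depend on $\omega$ only through $\xi:=(\omega\cdot V,\omega\cdot V',\omega\cdot Y',\omega\cdot Y'')$. They are smooth in $(\alpha,\xi)$ for small $\xi$, with derivatives bounded independently of $n$.

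The same holds for $\calJ$. Indeed, for $\tau\in\R^{n-1}$ orthogonal to $\omega$ we have $DF\,\tau=\tau-\cos\alpha\,(\tau\cdot Y')\gamma_0'$. The shear $u\mapsto u+\cos\alpha\,(u\cdot(Y'-\xi_3\omega))\gamma_0'$ has determinant one and maps this vector back to $\tau$. It reduces $\det DF$ to a $3\times3$ determinant, that of the sheared vectors $F,F_\alpha,F_s/\cos\alpha$ in the directions $\gamma_0,\omega,\gamma_0'$.

At $\xi=0$ we have $|F|=1$, $(g_{11},g_{12},g_{22})=(1,0,\sigma^2)$, and
\begin{align*}
\det DF&=(z\cdot\gamma_0)(z'\cdot\gamma_0'+\cos\alpha\,V'\cdot Y')-(z'\cdot\gamma_0)(z\cdot\gamma_0'+\cos\alpha\,V\cdot Y')\\
&=\sigma\big(1-\tfrac12|V|^2-\tfrac12|V'|^2+\cos\alpha\,V'\cdot Y'+O(b^3)\big),
\end{align*}
because $z$ and $z'/\sigma$ are orthonormal. At $\alpha=0$ we have $g_{11}=1+\xi_3^2-(\xi_1-\xi_3\,z\cdot\gamma_0')^2$. We now use Taylor's formula in $\xi$, with $\E\xi=0$ and $\E(\omega\cdot u)(\omega\cdot v)=\eps\,u\cdot v$ for $u,v\in\R^{n-1}$. For $g_{11}$ we apply it to the difference from the value at $\alpha=0$, whose Hessian in $\xi$ is $O(\alpha)$. The result is
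\begin{equation}\label{avg}
\begin{split}
\E g_{11}&=1+\eps(|Y'|^2-|V|^2)+O(\eps(\alpha+b)b^2),\\
\E g_{12}&=O(\eps b^2),\qquad\E g_{22}=\sigma^2+O(\eps b^2),\\
\E\calJ&=\sigma^{-1}+\tfrac12|V|^2+\tfrac12|V'|^2-V'\cdot Y'+O((\alpha+b+\eps)b^2).
\end{split}
\end{equation}

\emph{Step 3: integration.} Let $\langle\cdot\rangle$ now denote the average in $(s,\omega)$. Since $p/2+\eps\le1$, concavity gives
\begin{equation}\label{conc}
q^{-p}\langle\calQ^{p/2}\calJ^\eps\rangle-1\le\tfrac p2\big(q^{-2}\langle\calQ\rangle-1\big)+\eps\big(\langle\calJ\rangle-1\big)=:I(\alpha).
\end{equation}
Where $q=0$ we have $\calQ=0$, and such $\alpha$ can be ignored. Thus $\mathcal E(K)\le2\pi E_0+2\pi\int I\,dE$.

For $\alpha<t$ we have $|w_s|=a$ and, by \eqref{two}, $\sigma|w_\alpha|\le|a'|\le C\alpha^{1/2}$. From \eqref{two}, \eqref{freq} and \eqref{avg},
\[
I\le\tfrac\eps2\big(\langle|V'-Y'|^2\rangle-\calD\big)+C_k\,\eps\,(\alpha^{1/2}+\delta+\eps)\calD .
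\]
By \eqref{aest}, $\eps E(0,t)=1+o(1)$ and $\int_0^t\alpha^{1/2}dE\le C$. Hence
\begin{equation}\label{inner}
\int_0^tI\,dE\le-\tfrac12\calD+C\calD_k+(C_k\delta+o(1))\calD .
\end{equation}

For $\alpha>t$, orthogonality gives $\langle|w_s|^2\rangle\le a^2(1-\zeta\calD_k)$. Moreover $\langle|H|^2\rangle\le C\calD/k^2$ and $|\langle\sigma^2\hat\gamma\cdot H\rangle|=|\langle(\sigma^2\hat\gamma-\gamma_0)\cdot H\rangle|\le C\calD/k$. With \eqref{two} this gives $\cos^2\alpha\,\langle\sigma^2|w_\alpha|^2\rangle\le a'^2\cos^2\alpha+C_tq^2\calD/k$. For small $\delta$ we also have $|w_s|+\cos\alpha\,|w_\alpha|\le Cq$ pointwise. Therefore
\[
I\le-\frac{\zeta a^2}{2q^2}\,\calD_k+\Big(\frac{C_t}k+C_k\eps\Big)\calD,
\]
and \eqref{aest} yields, for large $n$,
\begin{equation}\label{outer}
\int_t^{\pi/2}I\,dE\le-c\log\frac{\alpha_0}{2t}\;\calD_k+\Big(\frac{C_t}k+o(1)\Big)\calD .
\end{equation}
We choose $t$ so that the terms with $\calD_k$ in \eqref{inner} and \eqref{outer} have a nonpositive sum. Then we take $k$ large, $\delta$ small and $n$ large. This gives $\int I\,dE\le-\calD/4$, and proves \eqref{EK}.
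\end{proof}

From now on $t$, $k$ and $\delta$ are fixed absolute constants. The next lemma allows the curve to be rough on short arcs.

\begin{lemma}\label{surgery}
Let $\gamma$ be an $n^4$-chord-arc closed curve. Suppose that a curve $\hat\gamma$ as in Lemma \ref{local} is obtained from $\gamma$ by replacing at most countably many non-overlapping arcs $\gamma_j$, of length $\ell_j\le\delta$, by their chords, of length $d_j\ge\ell_j/2$. Then
\[
\|\gamma\|^p\le2\pi E_0-c\,\calD(\hat\gamma)+\sum_j\Big(\frac{\ell_j^\eps}\eps(\ell_j-d_j)+C\ell_j\Big).
\]
\end{lemma}
\begin{proof}
We keep the notation of the previous proof, and order the arcs so that $\ell_1\ge\ell_2\ge\cdots$. Let $I_j$ be the parameter interval of the $j$-th chord. Let $\chi_j(\alpha)$ be $1$ on $[0,\ell_j]$, $0$ beyond $2\ell_j$, and affine in between. We remove the field emitted by the chords, setting
\[
K^*:=K-\sum_j1_{I_j}(s)\,\chi_j\,a\,\hat\gamma'\otimes\Psi_\alpha .
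\]
On $I_j\times(0,\ell_j)$ we have $|K^*|\le C\alpha^{1/2}$. There we also have $\E|K|^pJ^{-\eps}\ge1-C\eps-C\alpha^{1/2}$, because $\calJ^\eps=1+O(\eps)$ and, by Taylor's formula in $\xi$, $\E g_{11}^{1/2}=1+O(\eps)$. On $I_j\times(\ell_j,2\ell_j)$ we have $|K^*|\le C$. Hence
\begin{equation}\label{removed}
\mathcal E(K^*)\le\mathcal E(K)-\sum_jd_j\big(\ell_j^\eps/\eps-C\big).
\end{equation}

Changing variables with $\Sigma^{-1}\circ\Psi$, we write $-\E\iint K^*:D\tilde\varphi(\Psi)=\int_{\R^n}M:D\varphi\,dm$. By conformality, $|M|^pm$ is the image of the measure defining $\mathcal E(K^*)$. Thus $\|M\|_p^p=\mathcal E(K^*)$. Since $\Psi$ is bi-Lipschitz, we also have $\|M\|_{L^p(B_r(x))}\le Cnr$ for $x$ on $\hat\gamma$ and all $r>0$.

By \eqref{stokes} and an integration by parts in $\alpha$, $\gamma(\varphi)=\int M:D\varphi\,dm+\sum_jT_j(\varphi)$, where
\[
T_j(\varphi):=\gamma_j(\varphi)+\E\int_{I_j}\int_0^{2\ell_j}(\chi_ja)'\,\hat\gamma'\cdot\tilde\varphi(\Psi)\,d\alpha\,ds .
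\]
This functional vanishes on constants and is supported in a ball $B_j$ of radius $C\ell_j\ge2\ell_j$, centered at an endpoint of $\gamma_j$. To estimate it we may assume $\varphi_{B_j}=0$. By Lemma \ref{small}(ii) with $h=\ell_j$, and \eqref{poinc}, the first term is bounded by $(\nu+C)\ell_j\|D\varphi\|_{L^n(B_j)}$. Since $d_j\int|(\chi_ja)'|^p\rho^{-\eps}\le C$, H\"older's inequality bounds the second term by $C\|\varphi\|_{L^n(B_j)}\le C\ell_j\|D\varphi\|_{L^n(B_j)}$. By the Hahn--Banach theorem, $T_j(\varphi)=\int N_j:D\varphi\,dm$, with $N_j$ supported in $B_j$ and
\begin{equation}\label{Nj}
\|N_j\|_p\le(\nu+C)\ell_j,\qquad\|N_j\|_p^p\le(1/\eps+C)\ell_j^p .
\end{equation}

It remains to control the overlaps. Let $M_j:=M+\sum_{i>j}N_i$. The chords with $i>j$ and $B_i\cap B_j\ne\emptyset$ lie in a ball of radius $C\ell_j$. As $\hat\gamma$ is bi-Lipschitz, their lengths add up to at most $C\ell_j$. Hence $\|M_j\|_{L^p(B_j)}\le Cn\ell_j$. Using $|u+v|^p\le2^\eps(|u|^p+|v|^p)$ on $B_j$,
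\[
\|M_{j-1}\|_p^p\le\|M_j\|_p^p+\|N_j\|_p^p+C\eps(n\ell_j)^p\le\|M_j\|_p^p+\|N_j\|_p^p+C\ell_j .
\]
We sum over $j$, and note that $M_j\to M$ in $L^p$ and $\|\gamma\|\le\|M_0\|_p$. The assertion follows from \eqref{EK}, \eqref{removed} and \eqref{Nj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that a normalized $n^4$-chord-arc curve $\gamma$ with $\|\gamma\|\ge2\pi R_0$ is a circle. By Lemma \ref{global}, $\calD:=\calD(\gamma)=o(1)$. We assume \eqref{wirt}, and set $X:=\gamma-\gamma_0$ and
\[
e(\lambda):=\int_{\{|X'|>\lambda\}}|X'|^2ds\le C\calD .
\]

Fix a small $\lambda>0$, independent of $n$. As in the Calder\'on--Zygmund decomposition, let $J_j$ be the maximal dyadic subintervals of $[0,2\pi]$ on which the mean of $|X'|$ exceeds $\lambda$, and let $\ell_j$ be their lengths. These means are at most $2\lambda$, we have $|X'|\le\lambda$ almost everywhere outside the $J_j$, and
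\begin{equation}\label{cz1}
\sum_j\ell_j\le4\lambda^{-2}e(\lambda/2)=o(1).
\end{equation}
The mean $v_j$ of $\gamma'$ over $J_j$ satisfies $|v_j-\gamma_0'|\le3\lambda$ on $J_j$, and the corresponding chord has length $d_j=|v_j|\ell_j$. Since $1-|v_j|\ge\frac12(1-|v_j|^2)$,
\begin{equation}\label{cz2}
\Delta:=\sum_j(\ell_j-d_j)\ge\frac12\sum_j\int_{J_j}|\gamma'-v_j|^2ds\ge\frac18\,e(6\lambda).
\end{equation}

We replace these arcs by their chords, dilate by $\theta:=2\pi/(2\pi-\Delta)=1+\theta\Delta/2\pi$, translate and reparametrize. This gives a normalized curve $\hat\gamma$ with $\|\hat\gamma'-\gamma_0'\|_{L^\infty}\le C\lambda$ and $\|\hat\gamma-\gamma\|_{L^\infty}\le C\sum\ell_j$. In particular $\calD(\hat\gamma)\ge\calD-C\sum\ell_j$.

For $\lambda\le\lambda_0$, an absolute constant, Lemma \ref{surgery} applies to a translate of $\theta\gamma$. On the other hand,
\[
\|\theta\gamma\|^p\ge2\pi E_0\,\theta\ge2\pi E_0+(1/\eps-C)\,\theta\Delta .
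\]
Let $\ell_*=o(1)$ be an upper bound for the $\theta\ell_j$, and note that $\Omega_n:=(1-\ell_*^\eps)/\eps\to\infty$. Comparing the two bounds on $\|\theta\gamma\|^p$ we obtain $c\calD+\Omega_n\Delta\le C\sum\ell_j$. By \eqref{cz1} and \eqref{cz2},
\[
c\,\calD+\tfrac18\Omega_n\,e(6\lambda)\le C\lambda^{-2}e(\lambda/2).
\]
With $\lambda=\lambda_0/12$ this gives $e(\lambda_0/2)\le o(1)\calD$. With $\lambda=\lambda_0$ it then gives $\calD\le o(1)\calD$. Hence $\calD=0$ for $n\ge n_0$, and $\gamma$ is a circle.

We apply this to the curve provided by Lemma \ref{select} with $[\cdot]=\|\cdot\|$, and obtain $2\pi R=\|\gamma_0\|$. Lemmas \ref{profile} and \ref{local} give $\|\gamma_0\|=2\pi R_0$, so $R=R_0$. By Lemma \ref{gauge}, after returning to Lebesgue measure, the optimal constant in \eqref{sharp} is $|S^{n-2}|^{-1/n}R_0=A_n$. Its asymptotics follow from $R_0\sim n$ and Stirling's formula.

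We turn to the equality cases. The pair $(\gamma_0,\varphi_0)$ gives equality, by the proof of Lemma \ref{profile}. Conversely, suppose that $\|D\varphi\|_n=1$ and $\mu(\varphi)=R|\mu|(\R^n)>0$. Define
\[
[T]:=\sup_{r>0,\ y\in\R^n}\big|T\big(\varphi(r\,\cdot+y)\big)\big| .
\]
By Lemma \ref{gauge} and density, this seminorm satisfies the assumptions of Lemma \ref{select}. There is therefore a circle $\gamma$ with $[\gamma]=\|\gamma\|$. The gradients of $\varphi(r\,\cdot+y)$ depend continuously on $(r,y)$ in $L^n$, and tend weakly to zero when $(r,y)$ leaves all compact subsets of $(0,\infty)\times\R^n$. The supremum defining $[\gamma]$ is thus attained. This means that $\gamma_*(\varphi)=\|\gamma_*\|$ for some oriented circle $\gamma_*$, which after a similarity we can take to be $\gamma_0$.

By strict convexity of $L^n$, $D\varphi$ is a multiple of $D\varphi_0$. The functionals $\mu/\|\mu\|$ and $\gamma_0/\|\gamma_0\|$ both attain their norm at $\varphi$. Since the $L^n$ norm is differentiable, they coincide.
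\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
For $\varphi\in C_c^\infty$, (i) follows from Lemma \ref{gauge} and Theorem \ref{main}. In general we approximate $D\varphi$ in $L^n$ by gradients of such fields $\varphi_i$, and take a weak-$*$ limit $\psi$ of $\varphi_i-Du_i$. Then $\varphi-\psi$ is curl-free, hence a gradient. Conversely, (i) implies \eqref{sharp} with the same constant, by mollification.

For (ii) we view $\mu$ as a measure on $\R^d\times\R^{n-d}$ and apply Theorem \ref{main} to $\varphi(x,y):=(\Phi(x,|y|),0)$. The field $\varphi_0$ has this form, and so do its approximations by radial cut-offs and mollifications. The constant is therefore optimal.
\end{proof}

\end{document}
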